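\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cF}{\mathcal F}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}

\title{Strongly non-planar dimers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study dimers on periodic bipartite graphs that are two-dimensional but need not be planar, with no smallness assumption on any weight. For every such graph, the free energy satisfies $\det D^2F\ge\pi^{-2}$ wherever the slope is not an integer point. Planar graphs give equality. Facets therefore occur only at integer slopes, and at almost every other point of the phase diagram the height change around a torus has fluctuations of order one, with Gaussian tails. For the graphs obtained by reflecting an arbitrary finite bipartite graph in the sides of an equilateral triangle, we prove that the height function converges to a Gaussian Free Field, whose amplitude is either zero or larger than an absolute constant. It is non-zero, for instance, for a stack of any odd number of honeycomb lattices, whatever the weight of the dimers between layers.
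\end{abstract}

\maketitle

\section{Introduction}

On a planar periodic bipartite graph, the phase diagram of the dimer model is known completely \cite{KOS}. The height function can be flat only if its slope is an integer point. At the other slopes inside the Newton polygon it scales to a Gaussian Free Field (GFF), whose amplitude does not depend on the graph. The thermodynamic form of this universality is the Monge--Amp\`ere equation $\det D^2F=\pi^{-2}$ for the free energy. All of this is derived from Kasteleyn's determinants, which are lost as soon as edges cross.

Prompted by a question of Sheffield, Giuliani, Renzi and Toninelli \cite{GRT} showed that the GFF survives when non-planar edges of small weight $\lambda$ are added inside the cells of a square lattice. The amplitude is multiplied by a factor $\nu=1+O(\lambda)$. Their proof relies on the fermionic Renormalization Group of \cite{GMT17,GMT20} and needs a planar model to perturb around. It does not apply to a stack of coupled planar lattices, even with weak coupling, because the uncoupled stack has several massless fields.

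This paper treats arbitrary weights. The first part concerns \emph{all} periodic bipartite graphs. We show that the Monge--Amp\`ere equation survives as an inequality, with the same constant: no dimer model is stiffer than a planar one. We also bound the finite-size corrections, which controls the height change around a torus. The second part concerns graphs with three families of mirror symmetries and an arbitrary fundamental cell. For these we prove convergence to the GFF, and we give an arithmetic condition on the cell that makes the limit non-degenerate for all weights.

Determinants are replaced throughout by the exchange of two matchings along a component of their symmetric difference. In the first part, this bounds the product of two eigenvalues of a transfer matrix with \emph{complex} weights by the leading eigenvalues of the two adjacent flux sectors. Combined with a twist in the manner of Lieb, Schultz and Mattis \cite{LSM,OYA}, it shows that a partial Legendre transform of $F$ is subharmonic. In the second part, the main difficulty is that a long double-dimer loop may be too thin to be seen in the height function, and we have no FKG inequality to rule this out. We show that small height fluctuations force fast decay of monomer correlations, by continuing these analytically in the position of a monomer, as in the Reeh--Schlieder theorem \cite{RS}.

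\subsection{The broader context: rough interfaces beyond the free-fermion point}

For height functions with convex potentials, Sheffield \cite{Sh} excluded smooth phases of non-integer slope, and Lammers \cite{La} found, for a class of such potentials, a universal gap in the amplitude of logarithmic fluctuations. Both works use monotonicity. Laslier and Lubetzky \cite{LL} have proved the GFF limit for tilted Ising interfaces at low temperature, which was one motivation of \cite{GRT}. Non-perturbative GFF limits have recently been obtained for the six-vertex model \cite{DKLM,ADHLM,OA1} and for other height models \cite{OA2,OA3}. We follow \cite{DKLM} in combining reflection positivity with a spectral representation. Reflection positivity in several families of mirrors is used in \cite{Qiu} to prove rotation invariance of two-point functions of spin systems.

For dimers, reflection positivity goes back to Heilmann and Lieb \cite{HL79}. Beyond planarity, a Mermin--Wagner theorem for monomers is proved in \cite{TW}, criteria for long-range order in \cite{KTW}, and a large deviation principle in $\Z^3$ in \cite{CSW}. Bilayers were studied in the physics literature \cite{DPD}. Our use of double covers starts from an inequality of Csikv\'ari \cite{Cs}.

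\subsection*{Organization of the article}
Section \ref{s:model} contains the definitions and results. In Section \ref{s:switch} we derive exact inequalities on tori and cylinders, from which Theorems \ref{t:MA} and \ref{t:torus} follow in Section \ref{s:gen}. In Section \ref{s:mirror} we construct the infinite-volume measure on a mirror graph and compute its covariance. Theorems \ref{t:GFF} and \ref{t:rough} are proved in Sections \ref{s:GFF} and \ref{s:rough}. Appendix \ref{s:ex} gives examples.

\section{Model and results}\label{s:model}

\subsection{The non-planar dimer model}

Let $G$ be a bipartite graph with a free, color-preserving action of $\Z^2$, finitely many orbits of vertices and of edges, and invariant weights $t_e>0$. We assume that $G/\Z^2$ has a perfect matching. After a choice of fundamental domain, each vertex $v$ lies in a cell $x(v)\in\Z^2$. For an edge $e$ with black endpoint $b_e$ and white endpoint $w_e$, put $d_e=x(w_e)-x(b_e)$.

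Let $G_{L_1,L_2}=G/(L_1\Z\times L_2\Z)$. For a perfect matching $M$ of this torus, $\sum_{e\in M}d_e=(L_1J_1,L_2J_2)$, where $J(M)\in\Z^2$ is the flux of $M$ through the two cycles of the torus. Up to a rotation by $\pi/2$, it is the usual height change. For a magnetic field $B\in\R^2$, let
\[
Z_{L_1,L_2}(B)=\sum_M\prod_{e\in M}t_e\,e^{B\cdot d_e},\qquad F(B)=\lim_{L\to\infty}\frac1{L^2}\log Z_{L,L}(B),
\]
and let $\PP_{L,B}$ be the corresponding probability measure for $G_{L,L}$. We check in Section \ref{s:cover} that the limit exists. The function $F$ is convex. Its gradient, the \emph{slope}, lies in the Newton polygon $\mathcal N$, the convex hull of the values of $J$ on $G_{1,1}$. Let
\[
\mathcal A=\{B:\ \nabla F(B)\text{ exists and is not in }\Z^2\}.
\]
For a planar graph, $\mathcal A$ is the amoeba of \cite{KOS}, up to a null set.

\subsection{Mirror graphs}

Let $n_1,n_2,n_3$ be unit vectors in $\R^2$ with sum zero. We call the six vectors $\pm n_j$ \emph{normals}, and the lines $\{x\cdot n_j=c\}$, $c\in\frac12\Z$, \emph{mirrors}. The mirrors cut the plane into equilateral triangles of two orientations, ``up'' and ``down''. Let $\mathbb T$ be the set of their corners. The translations in the group generated by the reflections form the lattice $\Gamma=\Z n_1+\Z n_2$, of index three in $\mathbb T$.

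\begin{definition}
Take any finite weighted bipartite graph $H$, and place it in an up triangle. For each side of the triangle, choose any set of vertices of $H$, called ports, and a positive weight for each of them. Copy these data to all triangles by reflections, exchanging the colors at each reflection. Join each port to its image across the corresponding side, by a crossing edge of the chosen weight. The resulting graph $G$ is a mirror graph if $G/\Gamma$ has a perfect matching.
\end{definition}

We locate each vertex at the center of its triangle. Let $q$ be the number of black vertices of $H$ minus the number of white ones. For a crossing edge, let $\sigma_e=1$ if its endpoint in the up triangle is black, and $\sigma_e=-1$ otherwise. The height function of a perfect matching $M$ is defined on $\mathbb T$, up to a constant, by
\begin{equation}\label{e:h}
h(y)-h(x)=\sum_{e\text{ crossing }xy}\sigma_e\one_{e\in M}-\frac q3
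\end{equation}
for each side $xy$ having an up triangle on its left. These increments sum to zero around every triangle. The height function of a reflected matching is the reflected height function. We extend $h$ affinely to each triangle.

\subsection{Results}

The first two theorems hold for every periodic graph $G$ as above.

\begin{theorem}\label{t:MA}
Suppose that $u\notin\Z^2$ and that, for a symmetric matrix $Q$,
\[
F(B+\zeta)\le F(B)+u\cdot\zeta+\tfrac12\zeta\cdot Q\zeta+o(|\zeta|^2)\qquad(\zeta\to0).
\]
Then $\det Q\ge\pi^{-2}$. In particular,
\begin{equation}\label{e:MA}
\det D^2F\ge\frac1{\pi^2}\quad\text{a.e. in }\mathcal A,\qquad \operatorname{Area}(\mathcal A)\le\pi^2\operatorname{Area}(\mathcal N),
\end{equation}
and $F$ can be affine on a non-empty open set only with a slope in $\Z^2$.
\end{theorem}

Both inequalities in \eqref{e:MA} are equalities for planar graphs \cite{KOS}. They have the form of the inequalities of Passare and Rullg{\aa}rd \cite{PR} for the amoeba of a polynomial, although here there is no characteristic polynomial.

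\begin{theorem}\label{t:torus}
Let $\xi\in\R^2$ have independent coordinates with the logistic density $1/(4\cosh^2(y/2))$. For all $L$ and $B$,
\begin{equation}\label{e:fs}
F(B)\le\frac1{L^2}\log Z_{L,L}(B)\le\E\,F(B+\xi/L).
\end{equation}
If $F$ has a second-order Taylor expansion at $B$, with gradient $u$ and Hessian $Q$, then for every $\zeta\in\R^2$
\begin{equation}\label{e:wind}
\limsup_{L\to\infty}\Big|\log\E_{L,B}\,e^{\zeta\cdot(J-Lu)}-\tfrac12\zeta\cdot Q\zeta\Big|\le\frac{\pi^2}6\operatorname{tr}Q .
\end{equation}
\end{theorem}

By Alexandrov's theorem, \eqref{e:wind} applies to almost every $B$. Its right side does not depend on $\zeta$. So, for almost every $B\in\mathcal A$, the variables $J-Lu$ are tight, and the Laplace transform of each limit point is within a constant factor of that of a Gaussian vector with $\det Q\ge\pi^{-2}$.

For mirror graphs we identify the scaling limit. The normalization of $\nu$ is that of \cite{GRT}; the honeycomb lattice has $\nu=1$.

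\begin{theorem}\label{t:GFF}
On a mirror graph, the measures $\PP_{L,0}$ converge to a mixing measure $\PP$. There is $\nu\in[0,\infty)$ such that, under $\PP$,
\begin{equation}\label{e:var}
\operatorname{Var}(h(x)-h(0))=\Big(\frac\nu{\pi^2}+o(1)\Big)\log|x|\qquad(|x|\to\infty).
\end{equation}
For every $f\in C_c^\infty(\R^2)$ of integral zero, $\int h(Lx)f(x)\,dx$ converges in law, as $L\to\infty$, to a centered Gaussian variable of variance
\[
-\frac\nu{2\pi^2}\iint f(x)f(y)\log|x-y|\,dx\,dy .
\]
\end{theorem}

\begin{theorem}\label{t:rough}
There is an absolute constant $\nu_0>0$ such that, on every mirror graph, either $\nu\ge\nu_0$ or $\operatorname{Var}(h(x)-h(0))$ is bounded. The first case holds if $q\notin3\Z$ and $G$ has an automorphism, preserving colors and weights, that acts on the triangles as the translation by one of their sides.
\end{theorem}

In particular, a stack of an odd number of honeycomb lattices scales to a non-degenerate GFF for all interlayer weights; see Appendix \ref{s:ex}.

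\begin{remark}
We do not prove convergence to the GFF without mirror symmetry, nor the Kadanoff--Haldane relation of \cite{GRT}. One also expects $\nu=\pi\sqrt{\det D^2F(0)}$, which suggests that $\nu_0=1$ is the optimal constant. We leave this open.
\end{remark}

\section{Switching inequalities}\label{s:switch}

\subsection{Two elementary tools}

The symmetric difference of two matchings $M,M'$ consists of disjoint loops and paths. We orient them by running along $M$ from black to white and along $M'$ from white to black. To \emph{switch} a component is to exchange $M$ and $M'$ along it. This reverses the component and preserves the product of the two weights, even if the weights are complex.

Let $Y_a$ be the real part of the point where a complex Brownian motion started at $0$ leaves the strip $|\Im\zeta|<a$. It is symmetric, with exponential tails and variance $a^2$, and $\E e^{isY_a}=1/\cosh(as)$. If $V$ is subharmonic on $\mathbb C$, $V(\bar\zeta)=V(\zeta)$ and $V(\zeta)\le C(1+|\Re\zeta|)$, the maximum principle gives
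\begin{equation}\label{e:strip}
V(y)\le\E\,V(y+Y_a+ia),\qquad y\in\R .
\end{equation}

\subsection{Double covers}\label{s:cover}

For $z\ge0$, let $Z_{L_1,L_2}(B,z)$ be the sum over all matchings, with an extra factor $z$ for each uncovered vertex. Put $f_{L_1,L_2}=(L_1L_2)^{-1}\log Z_{L_1,L_2}$. We omit $z$ when it is zero. These functions are Lipschitz in $B$, uniformly in $L_1,L_2$.

\begin{lemma}\label{l:cover}
With $e_1=(1,0)$, one has
\[
f_{2L_1,L_2}(B,z)\le f_{L_1,L_2}(B,z),\qquad f_{L_1,L_2}(B)\le\E f_{2L_1,L_2}\Big(B+\frac{Y_{\pi/2}}{L_1}e_1\Big),
\]
and likewise in the second direction.
\end{lemma}

\begin{proof}
The first inequality is that of \cite{Cs}. A matching of $G_{2L_1,L_2}$ projects to a family of disjoint doubled edges, paths and loops in $G_{L_1,L_2}$. A doubled edge has one lift and a path has two. A loop $\gamma$ has two lifts if its winding number $j_\gamma$ in the first direction is even, and none otherwise. For a pair of matchings of $G_{L_1,L_2}$ the counts are the same, except that every loop, having even length, counts twice. Hence $Z_{2L_1,L_2}$ is the total weight of the pairs $(M,M')$ for which all $j_\gamma$ are even. This is at most $Z_{L_1,L_2}^2$.

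Now let $z=0$ and $B'=B+\frac{i\pi}{2L_1}e_1$. In $|Z_{L_1,L_2}(B')|^2$, a pair has the extra factor $e^{i\pi(J_1(M)-J_1(M'))/2}$. Its average over all switchings is $\prod_\gamma\cos(\pi j_\gamma/2)$, which is at most one and vanishes unless all $j_\gamma$ are even. So $|Z_{L_1,L_2}(B')|^2\le Z_{2L_1,L_2}(B)$ for every real $B$. It remains to apply \eqref{e:strip}, with $a=\pi/2$, to $\log|Z_{L_1,L_2}(B+\zeta e_1/L_1)|$.
\end{proof}

For $z>0$, deleting an edge changes $\log Z$ by a bounded amount. Cutting into boxes then shows that $f_{L_1,L_2}(B,z)$ has a limit $F(B,z)$ as $\min(L_1,L_2)\to\infty$. Set $F(B)=\lim_{z\downarrow0}F(B,z)$. By Lemma \ref{l:cover}, $f_{L_1,L_2}(B,z)\ge F(B,z)$. Letting $z\downarrow0$, we get
\begin{equation}\label{e:lower}
F(B)\le f_{L_1,L_2}(B)\le f_{L_1,L_2}(B,z)\qquad\text{for all }z>0.
\end{equation}
Therefore $f_{L_1,L_2}\to F$ as $\min(L_1,L_2)\to\infty$. Counting only the $\Z^2$-periodic matchings, and using $F\le f_{1,1}$, we also see that $F(B)-\max_{u\in\mathcal N}u\cdot B$ is bounded.

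\subsection{The transfer matrix and its twist}

Fix $L$ and work on the cylinder $G/(\{0\}\times L\Z)$. A \emph{column} is the set of vertices with a given value of $x_1(v)$. A \emph{state} is any set $S$ of edges crossing the cut between two consecutive columns. Its charge is $N(S)=\sum_{e\in S}s_e$, where $s_e=1$ if $b_e$ is on the left of the cut and $s_e=-1$ otherwise.

For $\zeta\in\mathbb C$, define $T_\zeta(S,S')$ as a sum over the sets of edges, each touching or jumping over a given column, that cover every vertex of the column exactly once and cross the two adjacent cuts in $S$ and $S'$. The summand is the product of $t_ee^{\zeta d_{e,2}/L}$ over those edges whose black endpoint is in the column. A column has as many black as white vertices, so $T_\zeta$ preserves the charge. Let $T_{\zeta,N}$ be its block of charge $N$. Then
\begin{equation}\label{e:trace}
Z_{n,L}(a,b)=\sum_Ne^{naN}\operatorname{tr}T_{Lb,N}^n .
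\end{equation}
For real $y$, let $U_N(y)\in[-\infty,\infty)$ be the logarithm of the spectral radius of $T_{y,N}$.

\begin{lemma}\label{l:wedge}
\textup{(a)} If $N<N'$, then $U_N+U_{N'}\le U_{N+1}+U_{N'-1}$.

\textup{(b)} If $\lambda,\lambda'$ are eigenvalues of $T_{\zeta,N}$ with linearly independent eigenvectors, then
\[
\log|\lambda\lambda'|\le U_{N+1}(\Re\zeta)+U_{N-1}(\Re\zeta).
\]
\end{lemma}

\begin{proof}
For large $n$, an entry of $T^n_\zeta$ is a sum over edge sets that cover each vertex of $n$ consecutive columns exactly once, with prescribed dangling edges at both ends. We regard the outer ends of dangling edges as distinct. Let $\Sigma_N$ be the sum of the entries of $T_{\Re\zeta,N}^n$, so that $n^{-1}\log\Sigma_N\to U_N$.

Superpose two such sets, of charges $N$ and $N'$. Call a path \emph{traversing} if it joins the two ends. Then $N-N'$ is the number of paths that traverse from left to right minus the number that traverse from right to left. Switching one traversing path changes the charges to $(N\pm1,N'\mp1)$. Each new pair arises in at most $CL$ ways. If $N<N'$, some path traverses from right to left, so $\Sigma_N\Sigma_{N'}\le CL\,\Sigma_{N+1}\Sigma_{N'-1}$. This gives (a).

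For (b), consider a minor
\[
T^n(S_1,S_1')\,T^n(S_2,S_2')-T^n(S_1,S_2')\,T^n(S_2,S_1'),\qquad T=T_{\zeta,N}.
\]
In a pair with no traversing path, switch all the paths that end on the right. This exchanges $S_1'$ and $S_2'$ and leaves $S_1,S_2$ unchanged, so these pairs cancel. The other pairs contribute at most $CL\,\Sigma_{N+1}\Sigma_{N-1}$ in absolute value. The minors are the entries of $(\wedge^2T)^n$, which has the eigenvalue $(\lambda\lambda')^n$. Take $n$-th roots and let $n\to\infty$.
\end{proof}

\begin{proposition}\label{p:submean}
If $L$ does not divide $N$, then for all $y\in\R$
\begin{equation}\label{e:submean}
U_N(y)\le\tfrac12\,\E\big[U_{N+1}(y+Y_\pi)+U_{N-1}(y+Y_\pi)\big].
\end{equation}
\end{proposition}

\begin{proof}
The rotation $R$ of the cylinder by one cell commutes with $T_{\zeta,N}$. Let $V(\zeta)$ be the logarithm of the spectral radius of $T_{\zeta,N}$ on the $R$-invariant vectors. The logarithm of the spectral radius of a holomorphic matrix is subharmonic \cite{Ve}. Also $V(\bar\zeta)=V(\zeta)\le U_N(\Re\zeta)$. Averaging a non-negative Perron vector over rotations shows that $V=U_N$ on $\R$.

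Put $\omega=e^{2\pi i/L}$ and $D(S)=\prod_{e\in S}\omega^{s_ex_2(w_e)}$. Consider an edge set contributing to $T_\zeta(S,S')$, with column $\mathcal C$. Replacing $\zeta$ by $\zeta+2\pi i$ multiplies its weight by
\[
\prod_{e:\,b_e\in\mathcal C}\omega^{x_2(w_e)-x_2(b_e)}=\prod_{e:\,b_e\in\mathcal C}\omega^{x_2(w_e)}\prod_{e:\,w_e\in\mathcal C}\omega^{-x_2(w_e)}=\frac{D(S')}{D(S)}.
\]
The first equality holds because each vertex of $\mathcal C$ is covered once and each cell has equally many vertices of the two colors. Thus $T_{\zeta+2\pi i}=D^{-1}T_\zeta D$.

Let $v_\pm$ be $R$-invariant eigenvectors of $T_{y\pm i\pi,N}$ whose eigenvalues have modulus $e^{V(y+i\pi)}$. Then $v_-$ and $Dv_+$ are both eigenvectors of $T_{y-i\pi,N}$. They are linearly independent, because $D(RS)=\omega^ND(S)$ and $\omega^N\ne1$. Lemma \ref{l:wedge}(b) gives $2V(y+i\pi)\le U_{N+1}(y)+U_{N-1}(y)$. Now use \eqref{e:strip} with $a=\pi$.
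\end{proof}

\section{Proof of Theorems \ref{t:MA} and \ref{t:torus}}\label{s:gen}

\begin{proof}[Proof of Theorem \ref{t:MA}]
Let $I$ be the interior of the projection of $\mathcal N$ on the first axis. For $s\in I$ set
\[
g(s,b)=\inf_a\,(F(a,b)-sa).
\]
Define $g_L$ in the same way from $F_L(a,b)=L^{-1}\max_N(aN+U_N(Lb))$. By \eqref{e:trace}, $F_L=\limsup_nf_{n,L}$. So $F_L\ge F$ and $F_L\to F$ locally uniformly. For $(s,b)$ in a compact subset of $I\times\R$, the infima are therefore attained in a fixed bounded set, and $g_L\to g$ uniformly there. By Lemma \ref{l:wedge}(a), $U_N$ is finite on an interval of values of $N$ and is concave on it. Hence $g_L(N/L,b)=U_N(Lb)/L$.

Let $\eta=\pm1$ be a fair sign, independent of $Y_\pi$. For $s=N/L\in I\setminus\Z$, \eqref{e:submean} reads $g_L(s,b)\le\E g_L(s+\eta/L,b+Y_\pi/L)$. Multiply by a non-negative $\varphi\in C_c^\infty((I\setminus\Z)\times\R)$, sum over $s$, integrate over $b$, and move the shifts onto $\varphi$:
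\[
\frac1L\sum_{s\in\Z/L}\int g_L(s,b)\,L^2\Big[\E\varphi\Big(s+\frac\eta L,b+\frac{Y_\pi}L\Big)-\varphi(s,b)\Big]db\ge0 .
\]
The functions $g_L$ are uniformly Lipschitz in $b$ and $Y_\pi$ has exponential tails, so we may let $L\to\infty$. We obtain, in the sense of distributions,
\begin{equation}\label{e:subh}
\partial_s^2g+\pi^2\partial_b^2g\ge0\qquad\text{on }(I\setminus\Z)\times\R .
\end{equation}

Let $B,u,Q$ be as in the theorem. By convexity, $u=\nabla F(B)$ and $Q\ge0$. After exchanging the axes if necessary, $u_1\notin\Z$. Since $\mathcal N$ has integer vertices, $u_1\in I$. Moreover $g(u_1,B_2)=F(B)-u_1B_1$. For $\eps>0$, the choice $a=B_1+(s-Q_{12}b)/(Q_{11}+\eps)$ gives
\[
g(u_1+s,B_2+b)-g(u_1,B_2)\le u_2b-B_1s+\frac{Q_{22}b^2}2-\frac{(s-Q_{12}b)^2}{2(Q_{11}+\eps)}+o(s^2+b^2).
\]
By \eqref{e:subh}, the left side has non-negative mean over $(s,b)=\delta(\cos\alpha,\pi\sin\alpha)$, $\alpha\in[0,2\pi]$. Letting $\delta\to0$ gives $\pi^2Q_{22}(Q_{11}+\eps)\ge1+\pi^2Q_{12}^2$. Hence $\det Q\ge\pi^{-2}$.

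The first part of \eqref{e:MA} follows by Alexandrov's theorem. The second follows because the integral of $\det D^2F$ is at most the area of the set of subgradients of $F$. The last assertion is the case $Q=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:torus}]
The lower bound in \eqref{e:fs} is \eqref{e:lower}. For the upper bound, iterate the second inequality of Lemma \ref{l:cover} in both directions. In the limit, each coordinate of $B$ is shifted by $L^{-1}\sum_{j\ge0}2^{-j}Y^{(j)}$, where the $Y^{(j)}$ are independent copies of $Y_{\pi/2}$. The sum has characteristic function $\prod_{j\ge1}1/\cosh(2^{-j}\pi s)=\pi s/\sinh(\pi s)$. It is therefore logistic, with variance $\pi^2/3$.

If $F$ has a second-order expansion at $B$, then $0\le F(B+y)-F(B)-u\cdot y\le C|y|^2$ for all $y$. By \eqref{e:fs} and dominated convergence, every limit point of
\[
\log Z_{L,L}(B+\zeta/L)-L^2F(B)-Lu\cdot\zeta-\tfrac12\zeta\cdot Q\zeta
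\]
lies in $[0,\frac{\pi^2}6\operatorname{tr}Q]$. Subtracting the same quantity at $\zeta=0$ gives \eqref{e:wind}.
\end{proof}

\section{The infinite-volume measure on a mirror graph}\label{s:mirror}

From now on $G$ is a mirror graph and $B=0$. We write $\theta$ for a mirror, for the reflection in it, and for its action on functions. Translation by $a$ is denoted $\tau_a$.

\subsection{Reflection positivity}

On any graph with bounded degrees and weights, the monomer--dimer model with monomer weight $z>0$ has a unique Gibbs measure, which is the limit of the finite-volume measures \cite{HL72,BGKNT}. Call it $\PP_z$ for the graph $G$. It is invariant under all weight-preserving automorphisms.

Let $\mathcal S_\theta$ be the $\sigma$-field of the edges crossing the mirror $\theta$. A function lives \emph{on one side} of $\theta$ if it depends only on edges with an endpoint on that side. By uniqueness, given $\mathcal S_\theta$ the two sides are independent, and their laws are mirror images. So for $X,X'$ on the same side,
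\begin{equation}\label{e:Markov}
\E_z[X\,\theta X']=\E_z\big[\E_z(X|\mathcal S_\theta)\,\E_z(X'|\mathcal S_\theta)\big].
\end{equation}
In particular $\|X\|_\theta^2:=\E_z[X\,\theta X]$ lies between $0$ and $\E_zX^2$. For $X,X'$ on opposite sides,
\begin{equation}\label{e:CS}
|\E_z[XX']|\le\|X\|_\theta\|X'\|_\theta .
\end{equation}
If moreover $n$ is the normal of $\theta$ pointing towards $X'$, then
\begin{equation}\label{e:spec}
\E_z[X\,\tau_{kn}X']=\int_{[0,1]}\lambda^k\,\varrho(d\lambda),\qquad k=0,1,\dots,
\end{equation}
for a measure $\varrho$ of total variation at most $\|X\|_\theta\|X'\|_\theta$, which is positive if $X'=\theta X$. Indeed, for $f\in L^2(\mathcal S_\theta)$, the translate $\tau_nf$ is the reflection of $f$ in the next parallel mirror. By \eqref{e:Markov}, $f\mapsto\E_z(\tau_nf|\mathcal S_\theta)$ is a positive self-adjoint contraction, and \eqref{e:spec} is the spectral theorem for it.

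Call a measure on perfect matchings \emph{admissible} if it is invariant under all reflections and $\E[X\,\theta X]\ge0$ for every mirror $\theta$ and every local $X$ on one side of it. Such a measure satisfies \eqref{e:CS}. The function $F(0,z)$ is bounded for $z\le1$ and convex in $\log z$, so the monomer density under $\PP_z$ is $O(1/|\log z|)$. Every limit point of $\PP_z$ as $z\downarrow0$ is therefore admissible.

\subsection{The covariance}

For a finitely supported $f:\Gamma\to\R$ of sum zero, write $h(f)=\sum_af(a)h(a)$ and $\hat f(k)=\sum_af(a)e^{ik\cdot a}$. Let $\Gamma^*=\{k:k\cdot n_j\in2\pi\Z\text{ for all }j\}$.

\begin{proposition}\label{p:cov}
For every admissible measure, there are a continuous $\Gamma^*$-periodic function $S\ge0$ on $\R^2\setminus\Gamma^*$ and a constant $\chi\in[0,\infty)$ such that
\[
\E\,h(f)^2=\int_{\R^2/\Gamma^*}|\hat f(k)|^2S(k)\frac{dk}{(2\pi)^2},\qquad\lim_{k\to0}|k|^2S(k)=\chi .
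\]
\end{proposition}

\begin{proof}
The function $\psi(a)=\frac12\E(h(a)-h(0))^2$ is negative definite on $\Gamma$. It is invariant under the dihedral group of order $12$ generated by $a\mapsto-a$ and the reflections fixing $0$. By the L\'evy--Khintchine formula, it is the sum of a non-negative quadratic form and of $\int(1-\cos k\cdot a)\,\Sigma(dk)$, for a measure $\Sigma$ on the punctured torus. Reflection positivity for $h(jn)-h(0)$ gives $\psi(2jn)\le2\psi(jn)$ for each normal $n$, so the quadratic form vanishes. Thus $\E h(f)^2=\int|\hat f|^2d\Sigma$.

\emph{Regularity.} Fix a normal $n$, and let $\theta$ be the mirror $\{x\cdot n=0\}$. Write $(k_1,k_2)$ for coordinates in the frame $(n,n^\perp)$. Consider the semigroup $\{a\in\Gamma:a\cdot n\ge0\}$ with the involution $a\mapsto-\theta a$. By reflection positivity and Schoenberg's theorem, $e^{-\delta\psi}$ is positive definite on it for each $\delta>0$. A bounded positive definite function on an abelian semigroup with involution is a mixture of bounded semicharacters \cite[Theorem 4.2.8]{BCR}. Using also $\psi\circ\theta=\psi$, we find that $e^{-\delta\psi}$ is a mixture of the functions
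\[
a\mapsto\lambda^{2|a\cdot n|}e^{ip\,a\cdot n^\perp},\qquad\lambda\in[-1,1],\ p\in\R .
\]
Let $\Sigma_\delta$ be the measure with Fourier coefficients $e^{-\delta\psi}$, lifted periodically to $\R^2$. Away from the lines $k_1\in2\pi\Z$, it is then a mixture of the Poisson kernels
\begin{equation}\label{e:Poisson}
\frac{dk_1}{1-c\cos(k_1/2)}\otimes\delta_p(dk_2),\qquad|c|<1 .
\end{equation}
These densities have logarithmic derivative at most $1/|\sin(k_1/2)|$ in absolute value. Since $\delta^{-1}\Sigma_\delta\to\Sigma$ vaguely off $\Gamma^*$, the inequality of measures $|\partial_n\Sigma|\le\Sigma/|\sin(k\cdot n/2)|$ holds away from those lines.

At every $k$, at least two of the three numbers $|\sin(k\cdot n_j/2)|$ exceed a fixed multiple of $\operatorname{dist}(k,\Gamma^*)$. So $|\nabla\Sigma|\le C\Sigma/\operatorname{dist}(k,\Gamma^*)$. By mollification, either $\Sigma=0$, and we are done, or $\Sigma=S\,dk/(2\pi)^2$ with $S>0$ and
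\begin{equation}\label{e:Harnack}
|\nabla\log S(k)|\le C/\operatorname{dist}(k,\Gamma^*).
\end{equation}

\emph{Isotropy.} A harmonic mean of positive affine functions is concave. So \eqref{e:Poisson} and the continuity of $S$ show that, for each $k_2$, $1/S$ is a concave function of $v=1-\cos(k_1/2)$ for $0<k_1<2\pi$. In particular $vS(k_1,0)$ is non-decreasing, and $k_1^2S(k_1,0)$ has a finite limit $\chi$ as $k_1\to0$. If $\chi=0$, then \eqref{e:Harnack} finishes the proof.

If $\chi>0$, then by \eqref{e:Harnack} the functions $1/(\eps^2S(\eps k))-|k|^2/\chi$ are relatively compact in $C(\R^2\setminus\{0\})$ as $\eps\to0$. Let $u$ be a limit point. It has the dihedral symmetry and vanishes on the six normal rays. For fixed $k_2>0$, it is concave in $k_1^2$, and it is $o(k_1^2)$ at infinity by \eqref{e:Harnack}. Hence it is non-decreasing in $k_1>0$. The half-line $\{(k_1,k_2):k_1>0\}$ meets a normal ray at angle $\pi/3$ from $n$. So $u\ge0$ at angles in $[0,\pi/3]$, and $u\le0$ at angles in $[\pi/3,\pi/2]$. Each of these sectors contains a fundamental domain of the dihedral group. Therefore $u=0$.
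\end{proof}

Fix a frame $(n,n^\perp)$. Let $\lfloor x\rfloor$ be the point of the sublattice $\Gamma_0=\Z\times\sqrt3\Z$ of $\Gamma$ obtained by rounding down both coordinates of $x$. For $f$ supported in $\Gamma_0$, Proposition \ref{p:cov} holds with the integral taken over $[-\pi,\pi]\times[-\pi/\sqrt3,\pi/\sqrt3]$ and with $S$ replaced by $S_0(k)=S(k)+S(k+2\pi n)$.

Let $\mathcal G$ be the space of real functions $g$ on $\R$ with $\hat g\in C_c^\infty(\R\setminus\{0\})$. Let $\mu$ be a finite linear combination of functions in $C_c^\infty(\R^2)$ of integral zero and of measures $\delta_s\otimes g$, $g\in\mathcal G$. Put $h_L(\mu)=\int h(\lfloor Lx\rfloor)\mu(dx)$. Then
\begin{equation}\label{e:scal}
\lim_{L\to\infty}\E\,h_L(\mu)^2=\chi\int_{\R^2}\frac{|\hat\mu(k)|^2}{|k|^2}\frac{dk}{(2\pi)^2}.
\end{equation}
This is dominated convergence: on the rescaled rectangle, the transform of the discretized measure is at most $C\min(|k|,1,|k_2|^{-1})$.

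We will detect uncovered vertices as follows. Take $K=100$ equally spaced points $p_i$, $i\in\Z/K\Z$, on the unit circle. Let $D_i$ be the disc of radius $1/10$ about $p_i$, and let $\alpha_i$ be a fixed smooth probability density supported within $1/100$ of $p_i$. For large $r$ put
\[
X_i^r=h_r(\alpha_{i+1}-\alpha_i),
\]
where $h$ is computed from \eqref{e:h} along a fixed tree of sides inside $rD_i$. This defines a local function of an arbitrary matching. If all the vertices in and adjacent to the ring $\bigcup_irD_i$ are covered, then $\sum_iX_i^r$ is the total increment of $h$ around the ring. Hence, up to a fixed sign,
\begin{equation}\label{e:mono}
\sum_iX_i^r=\#\{\text{uncovered black vertices inside}\}-\#\{\text{uncovered white vertices inside}\}.
\end{equation}
Under an admissible measure, \eqref{e:scal} gives $\lim_r\E(X_i^r)^2\le c_0\chi$ with $c_0$ absolute. Also $\E X_i^rX_i^{r'}\to0$ as $r'\to\infty$ with $r$ fixed, since the corresponding transforms are bounded in $L^2(S_0\,dk)$ and tend to zero almost everywhere.

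\subsection{Absence of infinite paths}

An \emph{equilibrium measure} is a $\Gamma$-invariant measure on perfect matchings whose entropy plus mean log-weight per cell takes the maximal value $F(0)$. By upper semicontinuity of the entropy, all limit points of $\PP_z$ and of $\PP_{L,0}$ are equilibrium measures. Equilibrium measures are Gibbs measures, by the Lanford--Ruelle theorem \cite[Chapter 4]{Ru}.

\begin{proposition}\label{p:unique}
There is a unique equilibrium measure $\PP$. It is admissible. For two independent samples of $\PP$, all components of the symmetric difference are finite. Moreover, the covariance of a fixed local function with uniformly bounded local functions tends to zero as the supports of the latter go to infinity.
\end{proposition}

\begin{proof}
We use a Mermin--Wagner argument for two coupled copies. For $0<\eps\le1$, let $G_\eps$ consist of two copies of $G$ and, for each crossing edge $e=(b,w)$, of two \emph{twisted} edges $(b^1,w^2)$ and $(b^2,w^1)$ of weight $\eps t_e$. Let $\mathbb Q_{\eps,z}$ be its monomer--dimer measure and $p(\eps,z)$ its free energy per cell.

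A matching of $G_\eps$ projects to disjoint doubled edges, paths and loops of $G$. On a path, any set of crossing edges may be twisted, and on a loop any even set. Compared with $\eps=0$, a doubled crossing edge, a path with $m$ crossing edges and a loop with $m$ crossing edges thus gain the respective factors
\begin{equation}\label{e:factors}
1+\eps^2,\qquad(1+\eps)^m,\qquad\tfrac12\big[(1+\eps)^m+(1-\eps)^m\big].
\end{equation}
Given the projection, a given edge carries a twisted dimer with probability at most $\eps$, and two given edges do so with probability at most $2\eps^2$.

The weight of the dimers over $e$, as a function of the vertices they cover on the two sides, is a block-diagonal matrix with blocks $1$, $t_e\left(\begin{smallmatrix}1&\eps\\\eps&1\end{smallmatrix}\right)$ and $t_e^2(1+\eps^2)$. It is positive semidefinite. So $\mathbb Q_{\eps,z}$ is reflection positive for functions of the edges strictly on one side of a mirror and of the set of vertices on that side that are matched across it. As $(\eps,z)\to(0,0)$, twisted dimers and monomers disappear. Every limit law of the first copy is therefore admissible.

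\emph{Upper bound on $p$.} Fix a crossing edge $e$, and let $q_e$ be the indicator of the dimer $(b^1,w^2)$ minus that of $(b^2,w^1)$. We claim that $\mathbb Q_{\eps,z}(q_e^2)=o(\eps)$ as $(\eps,z)\to(0,0)$. It suffices to consider a sequence along which the measures converge.

Evaluate the $X_i^r$ on the untwisted dimers of the first copy. Given $\delta>0$, let $\bar X_i$ be the average of $X_i^r$ over many large, widely separated values of $r$, chosen so that $\bar X_i$ has second moment less than $\delta^2$ in the limit. By \eqref{e:mono}, $\sum_i\bar X_i$ equals $q_e$ up to a fixed sign, unless a fixed ball contains a monomer or another edge with a twisted dimer. The probability that this happens and that $q_e\ne0$ is $o(\eps)$. For each $i$, some mirror separates $e$ from all the discs $rD_i$ involved. By the Cauchy--Schwarz inequality \eqref{e:CS} for $\mathbb Q_{\eps,z}$,
\[
\mathbb Q_{\eps,z}(q_e^2)\le\sum_i|\mathbb Q_{\eps,z}(q_e\bar X_i)|+o(\eps)\le K\sqrt2\,\eps\,\delta+o(\eps).
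\]
This proves the claim. Since $\eps\,\partial_\eps p$ is the mean number of twisted dimers per cell, $\partial_\eps p\to0$ as $(\eps,z)\to(0,0)$. Hence
\begin{equation}\label{e:pup}
\limsup_{z\downarrow0}p(\eps,z)\le2F(0)+o(\eps).
\end{equation}

\emph{Lower bound on $p$.} Let $\mu,\mu'$ be equilibrium measures. Let $\rho$ be the mean number per cell of crossing edges that lie on infinite paths under $\mu\otimes\mu'$. All the factors \eqref{e:factors} are at least $1$, and the last two are at least $e^{\eps m/2}$ for $m\ge m_0(\eps)$. Apply the Gibbs variational inequality in a large box, with the restriction of $\mu\otimes\mu'$ as trial measure. Boundary terms are negligible, so $p(\eps,z)\ge2F(0)+\eps\rho/2$. With \eqref{e:pup}, this gives $\rho=0$.

Thus all components are finite loops. By the Gibbs property, switching the loops that meet a given finite set preserves $\mu\otimes\mu'$. It exchanges the two configurations on that set, so $\mu=\mu'$. In particular $\PP=\lim_{z\downarrow0}\PP_z$, which is admissible. The same switch bounds $|\operatorname{Cov}(X,X')|$ by $2\|X\|_\infty\|X'\|_\infty$ times the probability that one loop meets both supports.
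\end{proof}

\section{Proof of Theorem \ref{t:GFF}}\label{s:GFF}

The convergence of $\PP_{L,0}$ and mixing are contained in Proposition \ref{p:unique}. Put $\nu=\pi\chi$. Then \eqref{e:var} follows from Proposition \ref{p:cov}, and \eqref{e:scal} is the asserted limiting variance. By the ergodic theorem, $\int(h(Lx)-h(\lfloor Lx\rfloor))f(x)\,dx\to0$ in $L^2$. The measures $\delta_s\otimes g$ span a dense subspace for the norm in \eqref{e:scal}. So it suffices to prove that
\[
X=\sum_{j=1}^m\rho_{\lfloor Ls_j\rfloor}(g^j),\qquad\text{where }\rho_t(g)=\int h(\lfloor(t,Ly)\rfloor)\,g(y)\,dy,
\]
is asymptotically Gaussian, with variance $\lim\E X^2$, for all $s_j\in\R$ and $g^j\in\mathcal G$.

We regard $t=x\cdot n\in\Z$ as time, and we use a martingale approximation in the spirit of \cite{KV}. If the increments of $h$ are summed along the mirror $\{x\cdot n=t\}$, then $\rho_t(g)$ is a continuous function of the edges crossing this mirror. It is thus defined under $\PP_z$ as well. For an integer $\ell\ge1$ let
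\[
c_\ell(j)=\int_{-\pi}^\pi|1-e^{i\ell k}|^2e^{ij\ell k}S_0(k,0)\frac{dk}{2\pi}.
\]
By Proposition \ref{p:cov}, $c_\ell(j)\to0$ as $j\to\infty$, and $c_\ell(0)/\ell\to\chi$ as $\ell\to\infty$.

\begin{lemma}\label{l:rows}
Fix $\ell$, $m'$ and $g\in\mathcal G$. Under $\PP$, the variables $\sqrt L\,(\rho_{(j+1)\ell}(g)-\rho_{j\ell}(g))$, $0\le j<m'$, converge jointly to a centered Gaussian vector with covariance $\|g\|_2^2\,c_\ell(j-j')$. Their squares are uniformly integrable.
\end{lemma}

\begin{proof}
The covariances converge by Proposition \ref{p:cov}. A linear combination of these variables is a sum of the translates $\tau_{iv}O$, $i\in\Z$, with slowly varying coefficients. Here $v=\sqrt3\,n^\perp$, and $O=h(f)$ for a finitely supported $f$ of sum zero.

Take an \emph{oblique} mirror $\theta$, neither parallel nor orthogonal to $v$, such that $O$ lives on one side of it and $v$ points towards the other side. Let $\cF$ be the $\sigma$-field of the first side. Let $A_N$ be the sum of those $\tau_{iv}O$, $1\le i\le N$, that live on the second side; only a bounded number of terms is omitted. Then $\theta A_N$ is a sum of translates of $\theta O$ by consecutive multiples of a vector $v'\in\Gamma$ that is not parallel to $v$. By \eqref{e:CS}, and because $|\hat f|^2S$ is bounded,
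\[
\|\E(A_N|\cF)\|_2^2\le\E[A_N\,\theta A_N]\le C\int_{\R^2/\Gamma^*}\Big|\sum_je^{ijk\cdot v}\Big|\,\Big|\sum_je^{ijk\cdot v'}\Big|\,dk\le C\log^2(N+1),
\]
where $j$ runs over at most $N$ consecutive integers.

The theorem of Maxwell and Woodroofe \cite{MW} states that if the partial sums of a stationary, ergodic, adapted sequence satisfy $\sum_NN^{-3/2}\|\E(A_N|\cF)\|_2<\infty$, then they differ by $o(\sqrt N)$ in $L^2$ from a martingale with stationary ergodic increments. It applies here, since $\PP$ is mixing. Summing by parts, we may replace the $\tau_{iv}O$ by these increments. The martingale central limit theorem then gives a Gaussian limit whose variance is the limit of the variances. This also implies uniform integrability of the squares.
\end{proof}

Let $|\partial|$ be the Fourier multiplier $|p|$. For $t\in\ell\Z$ set
\[
g_{(t)}=\sum_j\one_{t+\ell\le Ls_j}\,e^{-(s_j-t/L)|\partial|}g^j,\qquad \Delta_t=\rho_{t+\ell}(g_{(t)})-\rho_t(g_{(t)}).
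\]
Put also $g_s=\sum_j\one_{s<s_j}e^{-(s_j-s)|\partial|}g^j$ and $\sigma^2=\chi\int\|g_s\|_2^2\,ds$. The transforms $\hat g^j$ vanish near zero, so all sums over $t$ and integrals over $s$ converge exponentially.

We first claim that, under $\PP$, as $L\to\infty$ with $\ell$ fixed,
\begin{equation}\label{e:QV}
\sum_t\Delta_t^2\to\frac{c_\ell(0)}\ell\int\|g_s\|_2^2\,ds\ \text{ in }L^1,\qquad\max_t|\Delta_t|\to0\ \text{ in }L^2 .
\end{equation}
Since $\E(\rho_\ell(g)-\rho_0(g))^2\le C_\ell\|g\|_2^2/L$, we may approximate $g_s$ by a compactly supported step function of $s$. Split the times into groups of $m'$ consecutive values. By stationarity, Lemma \ref{l:rows} and $c_\ell(j)\to0$, the average of $L\Delta_t^2$ over a group is close to its mean in $L^1$, when first $L$ and then $m'$ tends to infinity. This gives the first limit. The second follows from uniform integrability.

Let $\cF_t$ be the $\sigma$-field of the side $\{x\cdot n\le t\}$, and let $D_t=\Delta_t-\E_z(\Delta_t|\cF_t)$. These are martingale differences under $\PP_z$. We claim next that
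\begin{equation}\label{e:mart}
\E_z\Big(X-\sum_tD_t\Big)^2\to0,\qquad\sum_t\E_z(\Delta_t-D_t)^2\to0,
\end{equation}
in the sense of iterated upper limits as $z\downarrow0$, then $L\to\infty$, then $\ell\to\infty$. By linearity we may assume $m=1$ and write $g=g^1$. By \eqref{e:scal}, the covariance of $X$ and $\rho_{\lfloor Ls\rfloor}(g')$ tends to
\[
C(s,g')=\chi\int e^{-|s_1-s||p|}\,\frac{\hat g(p)\overline{\hat g'(p)}}{2|p|}\,\frac{dp}{2\pi}.
\]
In particular $\E_zX^2\to C(s_1,g)=\sigma^2$. By \eqref{e:QV}, $\sum_t\E_z\Delta_t^2\to\sigma^2$ as well. Identity \eqref{e:Markov} for the mirror at time $t$ gives
\[
\E_z[XD_t]=\E_z\big[X\big(\rho_{t+\ell}(g_{(t)})-\rho_{t-\ell}(g_{(t)})\big)\big].
\]
Let $z\downarrow0$ and sum by parts in $t$. Since $\partial_sg_s=|\partial|g_s$ for $s<s_1$, we obtain
\[
\sum_t\E_z[XD_t]\to2C(s_1,g)-2\int_{-\infty}^{s_1}C(s,|\partial|g_s)\,ds=2\sigma^2-\sigma^2=\sigma^2 .
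\]
The two quantities in \eqref{e:mart} add up to $\E_zX^2-2\sum_t\E_z[XD_t]+\sum_t\E_z\Delta_t^2$, which therefore tends to zero.

Finally, let $\ell=\ell(L)\to\infty$ slowly, and then choose $z=z(L)\downarrow0$ fast. For fixed $L$, the variables $X$, $\sum_t\Delta_t^2$ and $\max_t|\Delta_t|$ are continuous functions of the configuration. So their laws under $\PP_z$ and $\PP$ are asymptotically the same. By \eqref{e:QV} and \eqref{e:mart}, $\sum_tD_t^2\to\sigma^2$ in $L^1$ and $\max_t|D_t|\to0$ in $L^2$. These conditions imply that $\sum_tD_t$ converges in law to a centered Gaussian variable of variance $\sigma^2$ \cite[Theorem 3.2]{HH}. By \eqref{e:mart} the same holds for $X$, and $\E X^2\to\sigma^2$. \qed

\section{Proof of Theorem \ref{t:rough}}\label{s:rough}

\subsection{Monomer correlations}

Let $m_v=z^{-1}\one_{v\text{ uncovered}}$ and $W_z(A)=\E_z\prod_{v\in A}m_v$. In finite volume, $W_z(A)$ is the partition function with the vertices of $A$ deleted, divided by the full one.

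\begin{lemma}\label{l:W}
\textup{(a)} For $x\in A$,
\[
W_z(A)\le W_z(x)W_z(A\setminus\{x\})+\sum_{y\in A\setminus\{x\}}W_z(x,y)W_z(A\setminus\{x,y\}).
\]

\textup{(b)} If $x$ is an endpoint of an edge $e$ that crosses the mirror $\theta$, and $y\ne x$, then $W_z(x,y)^2\le W_z(y,\theta y)/t_e$.

\textup{(c)} For all ports $x\neq y$, both $W_z(x)^2$ and $W_z(x,y)$ are at most $1/\min_et_e$.
\end{lemma}

\begin{proof}
Part (a) is an inequality in the style of \cite{HL72}. Superpose a matching with $A$ deleted and an unconstrained matching, and switch the path that starts at $x$, which may be trivial. It ends either at another $y\in A$ or at a monomer. The map is injective and preserves weights.

For (b), take a finite volume that is symmetric under $\theta$. For a set $S$ of edges crossing $\theta$, let $t_S$ be the product of their weights, and let $\phi(S)$ be the partition function of one half with the endpoints of $S$ deleted. Define $\phi_y(S)$ in the same way on the half containing $y$, with $y$ deleted too; it is zero if $S$ covers $y$. Then $Z=\sum_St_S\phi(S)^2$ and $ZW_z(y,\theta y)=\sum_St_S\phi_y(S)^2$. According to the side of $x$, the quantity $ZW_z(x,y)$ equals
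\[
\sum_{S\not\ni e}t_S\,\phi(S\cup\{e\})\,\phi_y(S)\qquad\text{or}\qquad\sum_{S\not\ni e}t_S\,\phi(S)\,\phi_y(S\cup\{e\}).
\]
The Cauchy--Schwarz inequality gives (b).

The supremum of $W_z(x,y)$ over ports is at most $z^{-2}$, so it is finite. By (b) it is then at most $1/\min_et_e$. Finally, $W_z(x)^2\le W_z(x,\theta x)$ by \eqref{e:CS}.
\end{proof}

Choose a sequence $z\downarrow0$ along which $W_z(A)\to W(A)$ and $\E_z[Xm_xm_y]\to\langle X\rangle_{x,y}$, for all finite sets $A$ of ports, all ports $x\ne y$ and all local $X$. For any other vertex $v$, Lemma \ref{l:W} gives $zW_z(v,x,y)\le C\,\PP_z(v\text{ uncovered})^{1/2}\to0$. So $\langle\cdot\rangle_{x,y}$ is a positive measure of mass $W(x,y)$, under which $x$ and $y$ are the only uncovered vertices. Set
\[
W_*(r)=\sup\{W(x,\theta x):\ x\text{ a port},\ \operatorname{dist}(x,\theta)\ge r\}.
\]
For $r\ge1$, two points at distance at least $3r$ are separated by a mirror at distance at least $r$ from both. So \eqref{e:CS} gives, for ports $x,y$,
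\begin{equation}\label{e:Wstar}
W(x)^2\le W_*(r),\qquad W(x,y)\le W_*(r)\quad\text{if }|x-y|\ge3r .
\end{equation}

\begin{proposition}\label{p:decay}
There are absolute constants $C,\alpha>0$ such that, on every mirror graph with $\chi\le1$,
\[
\limsup_{r\to\infty}\frac{W_*(5r)}{W_*(r/4)}\le C\chi^\alpha\qquad(\text{with }0/0=0).
\]
\end{proposition}

\begin{proof}
We may assume $W_*>0$. By \eqref{e:spec}, $W(x,\theta x)$ does not increase as $\theta$ recedes from $x$. Hence $W_*(5r)=W(x,\bar y_r)$ for ports $x$ in a fixed cell and $\bar y_r$ at distance $10r+O(1)$ from $x$. We work along a sequence $r\to\infty$ that realizes the upper limit, with $x$ fixed and $\bar y_r/r\to\bar\eta$, where $|\bar\eta|=10$.

Let $I_i$ be the indicator of $\{|X_i^r|\ge1/K\}$. The ring $\bigcup_irD_i$ separates $x$ from $\bar y_r$, so \eqref{e:mono} gives
\begin{equation}\label{e:cover}
W_*(5r)\le\sum_i\langle I_i\rangle_{x,\bar y_r}.
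\end{equation}
In the absence of monomers, $\limsup_r\E I_i\le K^2c_0\chi$. We transfer this bound to \eqref{e:cover} by moving the second monomer around the ring.

Fix $i$. For $\eta\in\R^2$, let $\gamma(\eta)$ be the supremum of
\[
\limsup_r\frac{\langle I_i\rangle_{x,y_r}}{W_*(r/4)}
\]
over sequences of ports with $y_r/r\to\eta$. Call a normal $n$ \emph{good} if, for every $R$, there are $C,\alpha>0$ depending only on $R$ such that $\gamma(\eta)\le C\chi^\alpha$ whenever $\eta\cdot n>2$ and $|\eta|\le R$. Some normal has $\bar\eta\cdot n>2$. So, by \eqref{e:cover}, it suffices to show that all six normals are good.

\emph{One normal is good.} Take $n$ with $n\cdot p_i\ge\sqrt3/2$, and suppose that $\eta\cdot n<-2$. Let $\theta$ be a mirror with normal $n$ at level $r/2+O(1)$. It has $I_i$ on one side and $x,y_r$ on the other. The four points $x,y_r,\theta x,\theta y_r$ are at mutual distances at least $3r/4$. By Lemma \ref{l:W}(a) and \eqref{e:Wstar}, $W(x,y_r,\theta x,\theta y_r)\le10\,W_*(r/4)^2$. Then \eqref{e:CS} gives $\gamma(\eta)^2\le10K^2c_0\chi$. So $-n$ is good.

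\emph{If $n'$ is good and $n\cdot n'=1/2$, then $n$ is good.} Let $\eta\cdot n>2$, $|\eta|\le R$ and $y_r/r\to\eta$. Put $y_r'=y_r-\lfloor r/8\rfloor n$. Let $\theta$ be a mirror with normal $n$ at level $3r/2+O(1)$. It has $x$ and $I_i$ on one side and $y'_r$ on the other, and it is at distance at least $r/4$ from $x$ and $y_r'$. Since $0\le I_i\le1$, we have $\|I_im_x\|_\theta\le\|m_x\|_\theta$. Passing to the limit $z\downarrow0$ in \eqref{e:spec}, we get
\[
\frac{\langle I_i\rangle_{x,y_r'+kn}}{W_*(r/4)}=\Phi_r(k/r)\quad(k\ge1),\qquad\Phi_r(\zeta)=\int_{(0,1]}\lambda^{r\zeta}\varrho_r(d\lambda),
\]
where $\varrho_r$ has total variation at most one. The functions $\Phi_r$ are holomorphic and bounded by one on $\{\Re\zeta>0\}$, so they form a normal family. Any limit point $\Phi$ satisfies $|\Phi(\frac18+s)|\le\gamma(\eta+sn)$ for $s>0$.

For $s\in[2R+5,2R+6]$, we have $(\eta+sn)\cdot n'>2$ and $|\eta+sn|\le3R+6$. Since $n'$ is good, $|\Phi|\le C\chi^\alpha$ on the corresponding segment. The two-constants theorem gives $|\Phi(\frac18)|\le(C\chi^\alpha)^\beta$, where $\beta>0$ is the harmonic measure of the segment seen from $\frac18$, and depends only on $R$. Every limit point of $\langle I_i\rangle_{x,y_r}/W_*(r/4)$ is such a value $\Phi(\frac18)$. So $n$ is good.

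Three applications of this step reach all the normals.
\end{proof}

\subsection{Conclusion of the proof}

Choose $\chi_0\in(0,1]$ with $C\chi_0^\alpha<20^{-10}$, and put $\nu_0=\pi\chi_0$. Suppose that $\nu<\nu_0$. Then Proposition \ref{p:decay} gives $W_*(r)=O(r^{-10})$.

Consider two independent matchings in which two distant crossing edges $e,e'$ lie on the same loop. Delete $e$ and $e'$, and switch one of the two remaining arcs. Each matching then misses one endpoint of $e$ and one of $e'$. The map has bounded multiplicity and changes the weight by a bounded factor, if these endpoints are regarded as deleted. Apply it in finite volume with $z>0$, and pass to the limit. By \eqref{e:Wstar},
\[
\PP\otimes\PP\,(e,e'\text{ lie on the same loop})\le C\,W_*(\operatorname{dist}(e,e')/4)^2 .
\]
Summing over the $O(r)$ crossing edges at distance about $r/2$ from $e$, we find that the loop through $e$ has diameter at least $r$ with probability $O(r^{-19})$.

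Let $h,h'$ be the two height functions, and let $j_\gamma(x)$ be the winding number of the loop $\gamma$ around $x\in\mathbb T$. Up to a fixed sign, the increments of $h-h'$ are the sums of the increments of the $j_\gamma$. Given the unoriented loops, the orientations are independent and uniform. Hence
\[
2\operatorname{Var}(h(x)-h(y))=\E\sum_\gamma\big(j_\gamma(x)-j_\gamma(y)\big)^2\le4\sup_x\E\sum_\gamma j_\gamma(x)^2 .
\]
A loop of diameter at most $2r$ has $|j_\gamma|\le Cr$. If $j_\gamma(x)\ne0$, it contains one of the $O(r^2)$ crossing edges within distance $2r$ of $x$. So the right side is at most $C\sum_{r=1,2,4,\dots}r^4\,r^{-19}<\infty$. This proves the dichotomy.

Finally, let $q\notin3\Z$, and let $\tau$ be an automorphism as in the theorem, acting as the translation by a side $a$. It preserves each $\PP_z$, hence $\PP$, and it is mixing by Proposition \ref{p:unique}. Put $O=h(a)-h(0)$, so that $\sum_{0\le j<N}\tau^jO=h(Na)-h(0)$. The means of these sums are bounded, since $3a\in\Gamma$ and increments along $\Gamma$ are centered.

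If the variances were bounded too, then $O$ would be a coboundary: $O=\tau\Xi-\Xi$ for a real $\Xi\in L^2$. But $O\in\pm q/3+\Z$ by \eqref{e:h}, with a fixed sign. So $e^{2\pi i\Xi}$ would be an eigenfunction of $\tau$ with eigenvalue $e^{\pm2\pi iq/3}\ne1$, which contradicts mixing. Hence $\nu\ge\nu_0$. \qed

\appendix

\section{Explicit examples}\label{s:ex}

\emph{Stacks of honeycomb lattices.} Let $H$ be any finite weighted bipartite graph. Make every vertex a port for all three sides, with a weight that may depend on the vertex but not on the side. The mirror graph is the Cartesian product of $H$ with the honeycomb lattice. It is non-planar as soon as $H$ has an edge, and it is invariant under all translations in $\mathbb T$. By Theorems \ref{t:GFF} and \ref{t:rough}, its height function converges to a GFF with $\nu\ge\nu_0$ whenever $q\notin3\Z$, for all weights. If $H$ is a path with $k$ vertices, the graph is a stack of $k$ honeycomb lattices, and $q=\pm1$ for odd $k$.

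\emph{Slabs of the cubic lattice.} Let $G=\Z^2\times\{1,\dots,k\}$, with weight $1$ on horizontal edges and any weight on vertical ones. Take the periods $(1,1)$, $(1,-1)$ and the cell $\{(0,0),(1,0)\}\times\{1,\dots,k\}$. For odd $k$, the sum of the horizontal positions of the white vertices of the cell, minus that of the black ones, is $\pm(1,0)$. A state with zero mean current therefore has slope $\pm(\frac12,\frac12)$ in the basis of periods. By Theorem \ref{t:MA}, this flat slope is never a facet of an odd slab. These graphs are not mirror graphs, so only Theorems \ref{t:MA} and \ref{t:torus} apply.

\emph{The graphs of \cite{GRT}.} Theorems \ref{t:MA} and \ref{t:torus} hold for them for every $\lambda>0$, and they remain true if the extra edges are allowed to leave the cells.

\begin{thebibliography}{99}

\bibitem{ADHLM} E. Averous, H. Duminil-Copin, T. He, P. Lammers, I. Manolescu, \emph{Conformal invariance of the six-vertex model's height function}, arXiv:2610.07454.

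\bibitem{BGKNT} M. Bayati, D. Gamarnik, D. Katz, C. Nair, P. Tetali, \emph{Simple deterministic approximation algorithms for counting matchings}, Proc. STOC 2007, 122--127.

\bibitem{BCR} C. Berg, J. P. R. Christensen, P. Ressel, \emph{Harmonic Analysis on Semigroups}, Springer, 1984.

\bibitem{CSW} N. Chandgotia, S. Sheffield, C. Wolfram, \emph{Large deviations for the 3D dimer model}, arXiv:2304.08468.

\bibitem{Cs} P. Csikv\'ari, \emph{Lower matching conjecture, and a new proof of Schrijver's and Gurvits's theorems}, J. Eur. Math. Soc. {\bf 19} (2017), 1811--1844.

\bibitem{DPD} N. Desai, S. Pujari, K. Damle, \emph{Bilayer Coulomb phase of two dimensional dimer models: Absence of power-law columnar order}, arXiv:2011.04506.

\bibitem{DKLM} H. Duminil-Copin, K. K. Kozlowski, P. Lammers, I. Manolescu, \emph{Gaussian free field convergence of the six-vertex model with $-1\le\Delta\le-\frac12$}, arXiv:2603.06268.

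\bibitem{GMT17} A. Giuliani, V. Mastropietro, F. L. Toninelli, \emph{Height fluctuations in interacting dimers}, Ann. Inst. H. Poincar\'e Probab. Statist. {\bf 53} (2017), 98--168.

\bibitem{GMT20} A. Giuliani, V. Mastropietro, F. L. Toninelli, \emph{Non-integrable dimers: universal fluctuations of tilted height profiles}, Commun. Math. Phys. {\bf 377} (2020), 1883--1959.

\bibitem{GRT} A. Giuliani, B. Renzi, F. L. Toninelli, \emph{Weakly non-planar dimers}, arXiv:2207.10428.

\bibitem{HH} P. Hall, C. C. Heyde, \emph{Martingale Limit Theory and its Application}, Academic Press, 1980.

\bibitem{HL72} O. J. Heilmann, E. H. Lieb, \emph{Theory of monomer-dimer systems}, Commun. Math. Phys. {\bf 25} (1972), 190--232.

\bibitem{HL79} O. J. Heilmann, E. H. Lieb, \emph{Lattice models for liquid crystals}, J. Stat. Phys. {\bf 20} (1979), 679--693.

\bibitem{KOS} R. Kenyon, A. Okounkov, S. Sheffield, \emph{Dimers and amoebae}, Ann. of Math. {\bf 163} (2006), 1019--1056.

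\bibitem{KV} C. Kipnis, S. R. S. Varadhan, \emph{Central limit theorem for additive functionals of reversible Markov processes and applications to simple exclusions}, Commun. Math. Phys. {\bf 104} (1986), 1--19.

\bibitem{KTW} A. Klippel, L. Taggi, W. Wu, \emph{Dimer model and random lattice permutations with general weights}, arXiv:2609.29671.

\bibitem{La} P. Lammers, \emph{A dichotomy theory for height functions}, arXiv:2211.14365.

\bibitem{LL} B. Laslier, E. Lubetzky, \emph{GFF for 3D Ising interfaces in three moves of Tetris}, arXiv:2611.16943.

\bibitem{LSM} E. Lieb, T. Schultz, D. Mattis, \emph{Two soluble models of an antiferromagnetic chain}, Ann. Phys. {\bf 16} (1961), 407--466.

\bibitem{MW} M. Maxwell, M. Woodroofe, \emph{Central limit theorems for additive functionals of Markov chains}, Ann. Probab. {\bf 28} (2000), 713--724.

\bibitem{OA1} OpenAI, \emph{The Gaussian free field limit of the balanced six-vertex model with variance multiplier $1/\arcsin(c/2)$}, preprint (2026), github.com/openai/math.

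\bibitem{OA2} OpenAI, \emph{BKT universality for height and planar spin fields}, preprint (2026), github.com/openai/math.

\bibitem{OA3} OpenAI, \emph{The Gaussian free field limit of integer Lipschitz heights with two-arc boundary data}, preprint (2026), github.com/openai/math.

\bibitem{OYA} M. Oshikawa, M. Yamanaka, I. Affleck, \emph{Magnetization plateaus in spin chains: ``Haldane gap'' for half-integer spins}, Phys. Rev. Lett. {\bf 78} (1997), 1984--1987.

\bibitem{PR} M. Passare, H. Rullg{\aa}rd, \emph{Amoebas, Monge--Amp\`ere measures, and triangulations of the Newton polytope}, Duke Math. J. {\bf 121} (2004), 481--507.

\bibitem{Qiu} Z. Qiu, \emph{Universal rotational invariance of two-point functions in cubic lattice models: Ising, Potts and $O(N)$}, arXiv:2611.35889.

\bibitem{RS} H. Reeh, S. Schlieder, \emph{Bemerkungen zur Unit\"ar\"aquivalenz von Lorentzinvarianten Feldern}, Nuovo Cimento {\bf 22} (1961), 1051--1068.

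\bibitem{Ru} D. Ruelle, \emph{Thermodynamic Formalism}, 2nd ed., Cambridge University Press, 2004.

\bibitem{Sh} S. Sheffield, \emph{Random surfaces}, Ast\'erisque {\bf 304} (2005).

\bibitem{TW} L. Taggi, W. Wu, \emph{Mermin--Wagner theorem for dimers, monomer double-dimers, and spatial random permutations}, preprint (2023).

\bibitem{Ve} E. Vesentini, \emph{On the subharmonicity of the spectral radius}, Boll. Un. Mat. Ital. (4) {\bf 1} (1968), 427--429.

\end{thebibliography}
\end{document}
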